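\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\vr}{\varrho}
\allowdisplaybreaks

\begin{document}

\title{Global stability of the Lamb--Oseen vortex for the 2D nonhomogeneous
incompressible Navier--Stokes equations with obstacles and vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two-dimensional viscous incompressible flows with a prescribed
circulation at infinity, in the whole plane or outside a bounded obstacle with
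the no-slip condition. It is shown that the velocity converges in the energy norm
to the Lamb--Oseen vortex, for every value of the circulation and every
perturbation of finite energy. The initial density is only required to be
bounded, to be bounded below on average over large balls, and to have a mean
value at infinity. In particular, it may be discontinuous and contain infinitely
many vacuum bubbles. For constant density, the result removes the smallness of
the circulation from the theorems of Iftimie--Karch--Lacave, Gallay--Maekawa and
Maekawa on exterior flows.
\end{abstract}

\section{Introduction}

In a planar viscous fluid, vortices of the same sign merge and vortices of
opposite signs cancel. One therefore expects that after a long time only the
total circulation is remembered, and that the flow looks like a single spreading
vortex. Solid walls and variations of the density both create new vorticity, and
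the question is whether they can change this picture.

Let $\Omega$ be either $\R^2$ or an exterior domain in $\R^2$ with smooth
boundary. In this paper we consider the nonhomogeneous incompressible
Navier--Stokes equations
\begin{equation}\label{NS}
\begin{cases}
\vr_t+\dv(\vr u)=0,\\
(\vr u)_t+\dv(\vr u\otimes u)-\Delta u+\nabla P=0,\\
\dv u=0,
\end{cases}
\end{equation}
for the density $\vr\ge0$, the velocity $u$ and the pressure $P$, with
\begin{equation}\label{IC}
u|_{\partial\Omega}=0,\qquad (\vr,\vr u)|_{t=0}=(\vr_0,\vr_0u_0).
\end{equation}
When $\Omega=\R^2$ and $\vr\equiv1$, there is the explicit solution
$u=\alpha\Theta$, where
\begin{equation}\label{Oseen}
\Theta(x,t)=\frac{x^\perp}{2\pi|x|^2}\Big(1-e^{-|x|^2/4t}\Big).
\end{equation}
This is the Lamb--Oseen vortex with circulation $\alpha\in\R$. Its kinetic energy
is infinite unless $\alpha=0$.

For a homogeneous fluid in the whole plane, Giga--Kambe \cite{GK} and Carpio
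\cite{Ca} proved convergence to $\alpha\Theta$ under smallness assumptions.
Gallay--Wayne \cite{GW} then obtained it for every integrable initial vorticity.
Their proof relies on the maximum principle and on Lyapunov functionals for the
vorticity equation, which are lost in the presence of a boundary.

For a homogeneous fluid in an exterior domain, consider a vortex of circulation
$\alpha$ perturbed by $v_0\in L^2$. Iftimie--Karch--Lacave \cite{IKL} proved
convergence when $|\alpha|$ is below a threshold depending on $v_0$.
Gallay--Maekawa \cite{GM} obtained a threshold independent of $v_0$, and an
algebraic rate, for $v_0\in L^2\cap L^q$ with $1<q<2$. Maekawa \cite{Ma} obtained
such a threshold for all $v_0\in L^2$. These works leave open the case of large
$\alpha$, for which \cite{GM} shows that the energy of the perturbation grows at
most logarithmically in time.

For nonhomogeneous fluids, the finite energy theory is well developed even with
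vacuum; see \cite{LS,Li,De,LSZ,DM,HSWZ1,HSWZ2} and the recent papers
\cite{SV,FLW}. Much less is known when $\alpha\ne0$. Rodrigues \cite{Ro} proved
that $\alpha\Theta$ is asymptotically stable in $\R^2$ under small, regular and
localized perturbations of the vorticity and of a constant density. To the best
of our knowledge, convergence for large $\alpha$ and large perturbations has
remained open, both for exterior domains and for variable densities. Our aim is
to prove it in both cases.

We first fix the class of solutions. Let $L^2_\sigma$ and $\cV$ be the closures
in $L^2$ and $H^1$ of the set $C^\infty_{c,\sigma}(\Omega)$ of solenoidal test
fields. Let $\zeta$ be a smooth radial function which vanishes on a disc
containing $\R^2\setminus\Omega$ and equals one near infinity; take
$\zeta\equiv1$ if $\Omega=\R^2$. Put
\[
U(x,t)=\alpha\zeta(x)\Theta(x,t+1),\qquad v=u-U,\qquad u_0=U(\cdot,0)+v_0 .
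\]
The field $U$ is solenoidal. The functions $\vr$, $u$ and $v$ are extended by
zero to the obstacle.

\begin{definition}\label{def}
A pair $(\vr,u)$ is a \emph{solution} of \eqref{NS}--\eqref{IC} if the following
hold for every $T<\infty$.
\begin{itemize}
\item[(a)] $0\le\vr\le\|\vr_0\|_{L^\infty}$, $v\in L^2(0,T;\cV)$ and
$\vr^{1/2}v\in L^\infty(0,T;L^2)$.
\item[(b)] The equations and the initial conditions hold in the weak sense, with
test functions in $C_c^\infty(\R^2)$ for the density and in
$C^\infty_{c,\sigma}(\Omega)$ for the momentum.
\item[(c)] The function $E(t)=\|\vr^{1/2}v(t)\|_{L^2}^2$ is absolutely continuous
on $[0,T]$, $E(0)=\|\vr_0^{1/2}v_0\|_{L^2}^2$, and
\begin{equation}\label{EI}
\frac12E'+\int\nabla u:\nabla v\,dx+\int\vr\,\dot U\cdot v\,dx=0,
\qquad \dot U:=U_t+u\cdot\nabla U .
\end{equation}
\end{itemize}
It is a \emph{strong solution} if, in addition, $v\in L^\infty(0,T;\cV)$ and
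$\nabla^2u,\nabla P\in L^2(\Omega\times(0,T))$.
\end{definition}

Statements about individual times are understood outside a set of measure zero.
We assume that, for some $c_0,r_0>0$,
\begin{equation}\label{thick}
0\le\vr_0\in L^\infty,\qquad
\int_{B(x,r)}\vr_0\,dy\ge c_0r^2\quad\text{for all }x\in\R^2,\ r\ge r_0,
\end{equation}
and that $\vr_0$ has mean value one at infinity:
\begin{equation}\label{mean}
\vr_0(\lambda\,\cdot)\rightharpoonup1\quad\text{weakly-$*$ in }L^\infty(\R^2)
\text{ as }\lambda\to\infty .
\end{equation}
Any other positive mean value, and any constant viscosity, can be reduced to this
case by scaling. Our main result is the following.

\begin{theorem}\label{main}
Let $\alpha\in\R$ and $v_0\in L^2_\sigma$ be arbitrary, and let $\vr_0$ satisfy
\eqref{thick} and \eqref{mean}.
\begin{itemize}
\item[(i)] Every solution of \eqref{NS}--\eqref{IC} satisfies
\begin{equation}\label{conv1}
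\lim_{t\to\infty}\Big(\|\vr^{1/2}(u-\alpha\Theta)(t)\|_{L^2(\Omega)}^2
+\int_t^{2t}\|\nabla(u-\alpha\Theta)\|_{L^2(\Omega)}^2\,ds\Big)=0 .
\end{equation}
\item[(ii)] If $v_0\in\cV$, there exists a global strong solution. When
$\Omega=\R^2$, it also satisfies
\begin{equation}\label{conv2}
\lim_{t\to\infty}\Big(\|(u-\alpha\Theta)(t)\|_{L^2(\Omega)}
+t^{1/2}\|\nabla(u-\alpha\Theta)(t)\|_{L^2(\Omega)}\Big)=0 .
\end{equation}
\item[(iii)] If $\vr_0\equiv1$, the unique global solution of the classical
Navier--Stokes equations with initial velocity $u_0$ satisfies \eqref{conv2},
both in $\R^2$ and in exterior domains.
\end{itemize}
\end{theorem}

\begin{remark}
The existence and uniqueness of the solution in (iii) are known \cite{GM,IKL}. It
satisfies Definition \ref{def} and is smooth for $t>0$. By interpolation,
\eqref{conv2} gives $t^{1/2-1/p}\|u-\alpha\Theta\|_{L^p(\Omega)}\to0$ for
$2\le p<\infty$. Thus (iii) extends the convergence proved in \cite{IKL,GM,Ma} to
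all circulations. Unlike \cite{GW}, it does not require integrable vorticity.
\end{remark}

\begin{remark}
Conditions \eqref{thick} and \eqref{mean} hold for every bounded $\vr_0\ge0$ with
$\vr_0-1\in L^p$ for some $p<\infty$. They also hold for every bounded periodic
$\vr_0\ge0$ with mean one, such as a periodic array of vacuum bubbles. In contrast
with \cite{Ro}, the density need not be continuous or close to a constant, and it
need not have a pointwise limit at infinity.
\end{remark}

\begin{remark}
The proof uses compactness and gives no rate, so it does not extend the rates of
\cite{GM,Ro} to large data. We do not discuss uniqueness for variable density;
part (i) applies to all solutions.
\end{remark}

Let us describe the proof. We start from the way Liu--Liu--Tan--Zhong \cite{LLTZ}
treat vacuum in nematic liquid crystal flows, following \cite{LSZ}. They
propagate a lower bound for the mass in a ball, so that the velocity is
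controlled by $\vr^{1/2}u$ and $\nabla u$. They then test the momentum equation
with the material derivative and bound the pressure by the duality of
$\mathcal H^1$ and $BMO$, a device also found in \cite{De}. The resulting
inequality involves the velocity only through $\nabla u$. It is therefore
insensitive to infinite energy as well as to vacuum, and it yields part (ii). We
use the mass bound in a quantitative form: if $E\le N$, the density is bounded
below on average over all balls of radius comparable to $N^{1/4}t^{1/2}$ (Lemma
\ref{mass}). On bounded time intervals, this use of \eqref{thick} appears in
\cite{HSWZ1}.

The main new step is the bound $\sup_tE(t)<\infty$ for arbitrary $\alpha$
(Proposition \ref{bounded}). Suppose that $E$ reaches a large record value $N$.
The logarithmic estimate of \cite{GM}, started from earlier times, shows that $E$
was comparable to $N$ on an interval whose length in $\log t$ is comparable to
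$N$. The total dissipation on that interval is $O(N)$. Hence it contains a time at
which the scale-invariant dissipation is bounded independently of $N$. At such a
time, an estimate of the momentum in a negative norm gives $E\le CN^{3/4}$, a
contradiction. Negative norms are also used in \cite{GM}, where smallness of
$\alpha$ is needed to close the estimate.

With this bound we can rescale the solution, as in \cite{Ca,IKL}. The obstacle
shrinks to a point and disappears, as in \cite{ILL}, and the density becomes
constant. The limit is a bounded $L^2$ perturbation of $\alpha\Theta$ which
starts from a point vortex. The second new step shows that its vorticity is
bounded in $L^1$ (Theorem \ref{rigid}). The uniqueness theorem of \cite{GW,GGL}
then identifies the limit.

Section 2 collects the known results that we need. Section 3 contains the basic
a priori estimates and the construction of strong solutions. Theorem \ref{main}
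is proved in Section 4. The letters $C$ and $K$ denote constants that may depend
on $\Omega$, $\zeta$, $\alpha$ and the initial data, but not on time. We write
$\|\cdot\|_p$ for the $L^p$ norm in space.

\section{Preliminaries}

From now on we shift time so that the data are given at $t=1$. Then
$U(t)=\alpha\zeta\Theta(t)$. Set $\bar x=|x|+t^{1/2}$. Recall that
$\Theta_t=\Delta\Theta$, that $\Theta\cdot\nabla\Theta$ is a gradient, and that
$\Theta,\nabla\Theta=O(t^{-1})$ on bounded sets. Direct computation gives, for
$t\ge1$,
\begin{equation}\label{U1}
|U|\le C\bar x^{-1},\qquad |\nabla U|\le C\bar x^{-2},\qquad
|U_t|\le C\bar x^{-3},\qquad \|\bar x\,\Delta U\|_2\le Ct^{-1/2}.
\end{equation}
For $1\le s\le t$, Frullani's integral gives
\begin{equation}\label{U2}
\|U(t)-U(s)\|_2^2\le C\int_0^\infty\big(e^{-r^2/4t}-e^{-r^2/4s}\big)\frac{dr}r
\le C\log\frac ts .
\end{equation}
Finally, $\|U(t)-\alpha\Theta(t-1)\|_{H^1(\Omega)}\le Ct^{-1}$ for $t\ge2$. It is
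therefore enough to prove \eqref{conv1} and \eqref{conv2} with $v$ in place of
$u-\alpha\Theta$.

The first lemma combines the div-curl theorem of \cite{CLMS} with the duality of
$\mathcal H^1$ and $BMO$.

\begin{lemma}\label{hardy}
If $w\in H^1(\R^2)$ is solenoidal and $\nabla Q\in L^2(\R^2)$, then
$\partial_iw_j\partial_jw_i\in\mathcal H^1(\R^2)$ and
\[
|\langle Q,\partial_iw_j\partial_jw_i\rangle|
\le C\|Q\|_{BMO}\|\nabla w\|_2^2\le C\|\nabla Q\|_2\|\nabla w\|_2^2 .
\]
\end{lemma}

We shall use two uniqueness theorems. The first is due to DiPerna--Lions
\cite{DL}. The second is due to Gallay--Wayne \cite{GW}; see also
\cite[Theorem 1.1]{GGL}.

\begin{lemma}\label{transport}
Let $w\in L^1(0,T;L^2(\R^2)+L^\infty(\R^2))$ be solenoidal, with
$\nabla w\in L^1(0,T;L^2(\R^2))$. Then a bounded weak solution of
$\vr_t+\dv(\vr w)=0$ is determined by its initial value.
\end{lemma}

\begin{lemma}\label{dirac}
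Let $\omega\in C((0,\infty);L^1\cap L^\infty(\R^2))$ solve
$\omega_t+u\cdot\nabla\omega=\Delta\omega$, where $u$ is given by the
Biot--Savart law. If $\sup_t\|\omega(t)\|_1<\infty$ and
$\omega(t)\rightharpoonup\alpha\delta_0$ as $t\to0$, then $u=\alpha\Theta$.
\end{lemma}

Let $\mathbb P$ be the Leray projection and $\cA$ the Stokes operator in
$\Omega$. Dan--Shibata \cite{DS} proved that
$\|e^{-s\cA}f\|_\infty\le Cs^{-1/2}\|f\|_2$ for $s>0$ and $f\in L^2_\sigma$. Insert
this in $w=\int_0^\infty e^{-\mu s}e^{-s\cA}(\mu+\cA)w\,ds$ and optimize in
$\mu>0$. We obtain
\begin{equation}\label{agmon}
\|w\|_\infty^2\le C\|w\|_2\|\cA w\|_2\qquad\text{for }w\in D(\cA).
\end{equation}

The last lemma expresses the familiar fact that a point has zero capacity.

\begin{lemma}\label{dense}
The set $\cD$ of fields in $C^\infty_{c,\sigma}(\R^2)$ which vanish near the
origin is dense in $C^\infty_{c,\sigma}(\R^2)$ for the $H^1$ norm.
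\end{lemma}

\begin{proof}
Let $\varphi=\nabla^\perp\psi$ with $\psi\in C_c^\infty(\R^2)$. Let $\eta$ be
smooth, with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$, and put
$\eta_\delta(x)=\eta(\log|x|/\log\delta)$. Since $\psi-\psi(0)=O(|x|)$, the field
$\nabla^\perp(\eta_\delta(\psi-\psi(0)))$ has $H^1$ norm
$O(|\log\delta|^{-1/2})$ as $\delta\to0$. It equals $\varphi$ near the origin, so
we may subtract it from $\varphi$.
\end{proof}

\section{Global existence of strong solutions}

The goal of this section is the following result.

\begin{theorem}\label{exist}
Assume \eqref{thick} and $v_0\in\cV$. Then there is a global strong solution. If
$\Omega=\R^2$, it satisfies
\begin{equation}\label{H1}
\|\nabla u(t)\|_2^2\le\|\nabla u(s)\|_2^2\,
\exp\Big\{C\int_s^t\|\nabla u\|_2^2\,d\tau\Big\},\qquad 1\le s\le t .
\end{equation}
\end{theorem}

\subsection{A priori estimates}

The first two lemmas hold for every solution in the sense of Definition
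\ref{def}. Test the continuity equation with $U\cdot\varphi$ and subtract the
result from the momentum equation. This gives
\begin{equation}\label{weak}
\frac d{dt}\int\vr v\cdot\varphi\,dx
=\int(\vr v\otimes u-\nabla u):\nabla\varphi\,dx-\int\vr\,\dot U\cdot\varphi\,dx,
\end{equation}
first for $\varphi\in C^\infty_{c,\sigma}(\Omega)$ and then, by density, for
$\varphi\in\cV$. The next lemma adapts the logarithmic estimate of \cite{GM}.

\begin{lemma}\label{log}
There is $K\ge1$ such that, for $1\le s\le t$,
\begin{equation}\label{logE}
E(t)+\int_s^t\|\nabla v\|_2^2\,d\tau\le K\Big(1+E(s)+\log\frac ts\Big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $t$, and put $W=U(t)$, $Z(\tau)=U(\tau)-W$ and $w=u-W=v+Z$. The field $Z$ is
smooth, decays rapidly and takes values in $\cV$. Add \eqref{EI}, the identity
\eqref{weak} with the time-dependent test field $Z$, and the continuity equation
tested with $|Z|^2/2$. We find
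\[
\frac12\frac d{d\tau}\int\vr|w|^2dx+\|\nabla w\|_2^2
=-\int\nabla W:\nabla w\,dx-\int\vr\,\big((w+W)\cdot\nabla W\big)\cdot w\,dx .
\]
By \eqref{U1},
$\|\nabla W\|_2^2+\|\nabla W\|_\infty+\|W\cdot\nabla W\|_2\le C/t$. Hence
\[
\frac d{d\tau}\int\vr|w|^2dx+\|\nabla w\|_2^2\le\frac Ct\Big(1+\int\vr|w|^2dx\Big).
\]
Apply Gronwall's inequality on $[s,t]$, an interval of length less than $t$. We
have $w(t)=v(t)$, and $\int\vr|w|^2(s)\,dx\le2E(s)+C\log(t/s)$ by \eqref{U2}. Also
$\|\nabla v(\tau)\|_2^2\le2\|\nabla w(\tau)\|_2^2+C/\tau$. This proves
\eqref{logE}.
\end{proof}

\begin{lemma}\label{mass}
Let $N\ge1$ and suppose that $E\le N$ on $[1,T]$. Then, for $1\le t\le T$ and
$f\in H^1(\R^2)$,
\begin{equation}\label{poinc}
\|f\|_2\le C\|\vr^{1/2}(t)f\|_2+CN^{1/4}t^{1/2}\|\nabla f\|_2,
\end{equation}
where $C$ is independent of $N$ and $T$.
\end{lemma}

\begin{proof}
Let $B=B(x,r)$ with $r\ge2r_0$. Choose $\psi\in C_c^\infty(B)$ with
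$0\le\psi\le1$, $\psi=1$ on $B(x,r/2)$ and $|\nabla\psi|\le C/r$. The continuity
equation gives
\[
\Big|\frac d{ds}\int\vr\psi\,dy\Big|
\le CE^{1/2}\|\nabla\psi\|_2+C\|U\|_\infty\|\nabla\psi\|_1
\le C\big(N^{1/2}+rs^{-1/2}\big).
\]
By \eqref{thick}, it follows that
\[
\int_B\vr(t)\,dy\ge\frac{c_0}4r^2-C\big(N^{1/2}t+rt^{1/2}\big)\ge\frac{c_0}8r^2
\]
for $r=C_1N^{1/4}t^{1/2}$, if $C_1$ is a large constant. Let $f_B$ be the mean of
$f$ on $B$. Then
\[
\frac{c_0}8r^2|f_B|^2\le2\int_B\vr|f|^2dy+C\int_B|f-f_B|^2dy .
\]
Poincar\'e's inequality now yields
$\int_B|f|^2\le C\int_B\vr|f|^2+Cr^2\int_B|\nabla f|^2$. Integrating over the
centre $x\in\R^2$ gives \eqref{poinc}.
\end{proof}

We turn to the material derivative estimate of \cite{LSZ,LLTZ}. Let
$\Omega_n=\Omega\cap B(0,n)$ with $n$ large. Put $\kappa=0$ if $\Omega=\R^2$, and
$\kappa=1$ otherwise.

\begin{lemma}\label{material}
Let $(\vr,u,P)$ be a regular solution of \eqref{NS} in $\Omega_n$, with $u=0$ on
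$\partial\Omega_n$ and $0\le\vr\le\|\vr_0\|_\infty+1$. Let
$\dot u=u_t+u\cdot\nabla u$. Then, with $C$ independent of $n$,
\begin{gather}
\|\nabla^2u\|_2+\|\nabla P\|_2\le C\|\vr^{1/2}\dot u\|_2+C\kappa\|\nabla u\|_2,
\label{stokes}\\
\frac d{dt}\|\nabla u\|_2^2+\|\vr^{1/2}\dot u\|_2^2
\le C\big(\kappa+\|\nabla u\|_2^2\big)\|\nabla u\|_2^2 .\label{mat}
\end{gather}
\end{lemma}

\begin{proof}
On a disc, \eqref{stokes} is the usual Stokes estimate, whose constant is
invariant under dilation. Suppose that there is an obstacle, contained in
$B(0,R_0)$. Local regularity for the Stokes system \cite[Chapter IV]{Ga} bounds
$\|u\|_{H^2(\Omega_{2R_0})}+\|P-c\|_{H^1(\Omega_{2R_0})}$ by the right side of
\eqref{stokes}, for a suitable constant $c$. Write $u=\nabla^\perp\psi$, with
$\psi$ of mean zero on $\Omega_{2R_0}$. Multiply $\psi$ and $P-c$ by a cutoff
which vanishes on $B(0,R_0)$ and equals one outside $B(0,2R_0)$. The resulting
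pair solves a Stokes problem in $B(0,n)$ whose force obeys the same bound. The
estimate on the disc gives \eqref{stokes}.

Next, multiply $\vr\dot u=\Delta u-\nabla P$ by $\dot u$. All boundary terms
vanish because $u=0$ on $\partial\Omega_n$, and we get
\[
\frac12\frac d{dt}\|\nabla u\|_2^2+\|\vr^{1/2}\dot u\|_2^2
=-\int\nabla u:(\nabla u)^2\,dx+\int P\,\partial_iu_j\partial_ju_i\,dx .
\]
The first integral is zero, since the square of a trace-free $2\times2$ matrix is
a multiple of the identity. For the second, extend $u$ by zero. Extend $P$ into
the obstacle by a fixed extension operator, and then outside $B(0,n)$ by
inversion. This increases $\|\nabla P\|_2$ by a factor independent of $n$. By Lemma
\ref{hardy}, the integral is at most $C\|\nabla P\|_2\|\nabla u\|_2^2$. Now
\eqref{mat} follows from \eqref{stokes} and Young's inequality.
\end{proof}

\subsection{The proof of Theorem \ref{exist}}

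Let $\chi$ be a radial cutoff, supported in $B(0,1)$ and equal to one on
$B(0,1/2)$. Then $U^n=\chi(\cdot/n)U$ is solenoidal. For $t\le T\le n^2$, it
satisfies \eqref{U2} and the first three bounds in \eqref{U1}, uniformly in $n$.
Choose $v_0^n\in C^\infty_{c,\sigma}(\Omega_n)$ with $v_0^n\to v_0$ in $H^1$. Let
$\vr_0^n$ be the mollification of $\vr_0$ at scale $1/n$, plus $1/n$.

By Ladyzhenskaya--Solonnikov \cite{LS}, there is a global regular solution
$(\vr^n,u^n,P^n)$ in $\Omega_n$ with data $(\vr_0^n,U^n(1)+v_0^n)$ and no-slip
boundary condition. Extend $u^n$ by zero and $\vr^n$ by $\vr^n_0$, and put
$v^n=u^n-U^n$. The proofs of Lemmas \ref{log} and \ref{mass} apply uniformly in
$n$. Together with Lemma \ref{material} and Gronwall's inequality, they give
\[
\sup_{1\le t\le T}\|v^n\|_{H^1}^2+\int_1^T\!\!\int_{\Omega_n}
\big(\vr^n|\dot u^n|^2+|\nabla^2u^n|^2+|\nabla P^n|^2\big)\,dx\,dt\le C(T).
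\]

The time derivatives of $\vr^n$ and $\vr^nu^n$ are therefore bounded in
$L^2(1,T;H^{-1}_{\rm loc})$. Along a subsequence, both functions converge in
$C([1,T];H^{-1}_{\rm loc})$, while $v^n\rightharpoonup v$ in $L^2(1,T;\cV)$. Hence
$\vr^nu^n\rightharpoonup\vr u$ and
$\vr^nu^n\otimes u^n\rightharpoonup\vr u\otimes u$. Expanding the square, we
deduce that
\begin{equation}\label{strong}
\vr^n|v^n-v|^2\to0\quad\text{in }L^1(1,T;L^1_{\rm loc}(\R^2)).
\end{equation}
The limit satisfies (a) and (b) of Definition \ref{def}, and it has the
regularity of a strong solution.

To prove (c), we use the identity
\[
\tfrac12(\vr^n|v^n|^2)_t+\tfrac12\dv(\vr^nu^n|v^n|^2)
=\big(\Delta u^n-\nabla P^n-\vr^n\dot U^n\big)\cdot v^n,
\]
where $\dot U^n=U^n_t+u^n\cdot\nabla U^n$. On $\Omega_n$ we have
\[
(\Delta u^n-\nabla P^n)\cdot v^n
=\vr^n\dot u^n\cdot(v^n-v)+(\Delta u^n-\nabla P^n)\cdot v .
\]
By \eqref{strong} and the bounds on $v^n$ in $L^\infty(1,T;L^p)$,
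$2\le p<\infty$, the identity passes to the limit, together with its initial
value. Test the limit with $\chi(\cdot/R)$ and let $R\to\infty$. Since
$\vr u|v|^2$ is integrable and
$\int_\Omega(\Delta u-\nabla P)\cdot v=-\int\nabla u:\nabla v$, we obtain (c).

Finally, let $\Omega=\R^2$. The energy identity for $v^n$ reads
\[
E^n(T)+2\int_1^T\|\nabla v^n\|_2^2\,dt
=E^n(1)-2\int_1^T\!\!\int\big(\nabla U^n:\nabla v^n+\vr^n\dot U^n\cdot v^n\big)\,dx\,dt .
\]
The right side converges to the corresponding expression for $v$, by
\eqref{strong} and the decay in \eqref{U1}. Moreover, $\liminf E^n(T)\ge E(T)$ for
almost every $T$ along a subsequence. Comparison with \eqref{EI} shows that
$\nabla v^n\to\nabla v$ strongly in $L^2(1,T;L^2)$, and the same holds for
$\nabla u^n$. Inequality \eqref{H1} holds for $u^n$ by \eqref{mat} with
$\kappa=0$, so it passes to the limit. \qed

\section{Proof of Theorem \ref{main}}

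Let $(\vr,u)$ be any solution. We use the scale-invariant quantities
\[
a(t)=t^{1/2}\|\nabla v(t)\|_2,\qquad b(t)=\|v(t)\|_2,\qquad
m(t)=t^{-1/2}\int_1^t\big(1+a(s)^2\big)\frac{ds}{s^{1/2}} .
\]

\subsection{Uniform estimates}

\begin{lemma}\label{negative}
Let $N\ge1$ and suppose that $E\le N$ on $[1,T]$. Then, for $1\le t\le T$ and
$\varphi\in\cV$,
\begin{gather}
b(t)\le CE(t)^{1/2}+CN^{1/4}a(t),\label{b}\\
\Big|\frac d{dt}\int\vr v\cdot\varphi\,dx\Big|
\le CN^{1/2}\Big(t^{-1/2}(1+a^2)\|\nabla\varphi\|_2+t^{-3/4}\|\varphi\|_4\Big),
\label{dt}\\
E(t)\le\Big|\int\vr_0v_0\cdot v(t)\,dx\Big|
+CN^{1/2}\Big(a(t)m(t)+a(t)^{1/2}b(t)^{1/2}\Big).\label{key}
\end{gather}
The constant $C$ is independent of $N$ and $T$.
\end{lemma}

\begin{proof}
Inequality \eqref{b} is \eqref{poinc} with $f=v(t)$. Ladyzhenskaya's inequality
gives $\|v\|_4^2\le Ct^{-1/2}ab$. By \eqref{U1} and \eqref{b},
\begin{align*}
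\|\vr v\otimes u-\nabla u\|_2&\le Ct^{-1/2}\big(ab+N^{1/2}+1+a\big)
\le CN^{1/2}t^{-1/2}(1+a^2),\\
\|\vr\dot U\|_{4/3}&\le C\|\bar x^{-3}\|_{4/3}+CE^{1/2}\|\bar x^{-2}\|_4
\le CN^{1/2}t^{-3/4}.
\end{align*}
Inserting these in \eqref{weak} proves \eqref{dt}. Integration over $(1,t)$ gives
\begin{equation}\label{int}
\Big|\int\big(\vr v(t)-\vr_0v_0\big)\cdot\varphi\,dx\Big|
\le CN^{1/2}\Big(t^{1/2}m(t)\|\nabla\varphi\|_2+t^{1/4}\|\varphi\|_4\Big).
\end{equation}
The choice $\varphi=v(t)$ yields \eqref{key}.
\end{proof}

\begin{proposition}\label{bounded}
For all $t\ge1$,
\begin{equation}\label{unif}
E(t)+m(t)+\int_t^{2t}\big(a(s)^2+b(s)^2\big)\frac{ds}s\le C .
\end{equation}
\end{proposition}

\begin{proof}
Fix $T>1$ and write $N=1+\max_{[1,T]}E=1+E(t_*)$. Put $k=N/(4K)$, with $K$ as in
Lemma \ref{log}. We want to bound $N$ independently of $T$, so we may assume that
$k\ge2+E(1)$. By \eqref{logE},
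\[
E(t)\ge\frac{N-1}K-1-\log\frac{t_*}t\ge4k-2-\log\frac{t_*}t
\qquad\text{for }1\le t\le t_* .
\]
Taking $t=1$ shows that $\log t_*\ge3k$. Thus $t_0=e^{-k}t_*\ge1$. On the interval
$J=[t_0,t_*]$ we have
\begin{equation}\label{lower}
E(t)\ge2k=\frac N{2K}.
\end{equation}

We now find a time in $J$ at which $a$ and $m$ are bounded. By \eqref{logE},
\[
\int_Ja^2\,\frac{dt}t=\int_J\|\nabla v\|_2^2\,dt\le K(N+k)\le CN .
\]
Similarly, the integral of $a^2\,dt/t$ over any interval
$[s/2,s]\cap[1,T]$ is at most $CN$. Summing over $s=2^{-j}t_0$ gives
$m(t_0)\le CN$. By Fubini's theorem,
\[
\int_Jm\,\frac{dt}t\le2m(t_0)+2\int_J(1+a^2)\frac{ds}s\le CN .
\]
Since $\int_Jdt/t=k=N/(4K)$, there is a subset of $J$ of positive measure on which
$a^2+m\le C$, with $C$ independent of $N$ and $T$.

At such a time, \eqref{b} gives $b\le CN^{1/2}$, and \eqref{key} gives
\[
E(t)\le C\big(N^{1/2}+N^{3/4}\big).
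\]
Together with \eqref{lower}, this implies $N\le C$. Hence $E$ is bounded on
$[1,\infty)$. The bounds on $a$ and $b$ follow from \eqref{logE} and \eqref{b},
and the bound on $m$ follows by dyadic summation.
\end{proof}

\subsection{A rigidity theorem}

We next identify the possible scaling limits. The equation below says that
$\alpha\Theta+V$ solves the homogeneous Navier--Stokes equations in $\R^2$.

\begin{theorem}\label{rigid}
Let $\alpha\in\R$, and let
$V\in L^\infty(0,\infty;L^2_\sigma(\R^2))\cap L^2_{\rm loc}((0,\infty);H^1(\R^2))$
be a weak solution of
\begin{equation}\label{V}
V_t-\Delta V+\mathbb P\dv G=0,\qquad
G=V\otimes V+\alpha(\Theta\otimes V+V\otimes\Theta).
\end{equation}
If $V(t)\rightharpoonup0$ in $L^2$ as $t\to0$, then $V\equiv0$.
\end{theorem}

\begin{proof}
In this proof, constants depend on $\alpha$ and $V$. On the time interval
$[1/2,1]$, the field $\Theta$ is smooth with bounded derivatives. The standard
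two-dimensional regularity theory therefore bounds $\|V(1)\|_{H^j}$ in terms of
$j$, $\alpha$ and $\|V(1/2)\|_2$. The hypotheses are invariant under
$V\mapsto\lambda V(\lambda x,\lambda^2t)$. Hence
\begin{equation}\label{smooth}
\|\nabla^jV(t)\|_2\le C_jt^{-j/2}\quad(j\ge0),\qquad
\|V(t)\|_\infty+\|G(t)\|_2\le Ct^{-1/2}.
\end{equation}
Integrating \eqref{V} from time zero, we obtain
\begin{equation}\label{Hm1}
\Big|\int V(t)\cdot\varphi\,dx\Big|\le Ct^{1/2}\|\nabla\varphi\|_2
\qquad\text{for }\varphi\in H^1(\R^2).
\end{equation}

\emph{Step 1: the case $\alpha=0$.} The energy equality shows that $\|V(t)\|_2$ is
nonincreasing and that $\int_0^\infty\|\nabla V\|_2^2\,dt<\infty$. Hence
$t^{1/2}\|\nabla V(t)\|_2\to0$ along some sequence $t\to0$. By \eqref{Hm1} with
$\varphi=V(t)$, we have $\|V(t)\|_2\to0$ along that sequence. So $V\equiv0$.

\emph{Step 2: smallness far from the vortex.} For general $\alpha$, put
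\[
p(R)=\sup_{t>0}\ \sup_{|x|\ge Rt^{1/2}}t^{1/2}|V(x,t)|,\qquad
q(R)=\sup_{t>0}\|V(t)\|_{L^2(|x|\ge Rt^{1/2})}.
\]
We claim that $p(R)\to0$ as $R\to\infty$. Otherwise there are points $(x_n,t_n)$
such that $y_n=x_n/t_n^{1/2}$ tends to infinity and
$t_n^{1/2}|V(x_n,t_n)|\ge c>0$. The fields
\[
V_n(x,t)=t_n^{1/2}V(x_n+t_n^{1/2}x,t_nt)
\]
satisfy \eqref{smooth} and \eqref{Hm1} uniformly. They solve \eqref{V} with
$\Theta$ replaced by $\Theta(\cdot+y_n,\cdot)$, which tends to zero locally
uniformly. The equation also bounds their time derivatives. A subsequence thus
converges locally uniformly in $\R^2\times(0,\infty)$ to a solution of \eqref{V}
with $\alpha=0$, which still satisfies \eqref{smooth} and \eqref{Hm1}. This limit
is nonzero at $(0,1)$, contradicting Step 1.

\emph{Step 3: algebraic decay.} Since $V(s)\rightharpoonup0$ as $s\to0$,
Duhamel's formula reads
\[
V(t)=-\int_0^te^{(t-s)\Delta}\mathbb P\dv G(s)\,ds .
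\]
The operator $e^{\tau\Delta}\mathbb P\dv$ has norm at most $C\tau^{-1/2}$ on $L^2$,
and its kernel is bounded by $C(|x|+\tau^{1/2})^{-3}$; see \cite[Chapter 11]{LR}.
Let $R\ge2$ and $r=Rt^{1/2}$, and split $G$ at the circle $|y|=r/2$. For $s\le t$
we have $r/2\ge(R/2)s^{1/2}$, so
\begin{align*}
\|G(s)\|_{L^2(|y|\ge r/2)}&\le Cs^{-1/2}\big(p(R/2)+R^{-1}\big)q(R/2),\\
\|G(s)\|_{L^1(|y|<r/2)}&\le C+C\|\Theta(s)\|_{L^2(|y|<r)}\le C(r^2/s)^{1/8}.
\end{align*}
For the first part we use the operator bound and
$\int_0^t(t-s)^{-1/2}s^{-1/2}ds=\pi$. For the second we use that the kernel has
norm at most $Cr^{-2}$ in $L^2(|x|\ge r/2)$. This gives
\[
q(R)\le C\big(p(R/2)+R^{-1}\big)q(R/2)+CR^{-7/4}.
\]
By Step 2, the coefficient of $q(R/2)$ is at most $1/8$ for large $R$. Since $q$ is
bounded and $2^{7/4}<8$, iteration yields $q(R)\le CR^{-7/4}$ for $R\ge1$.

\emph{Step 4: integrability of the vorticity.} Apply the Gagliardo--Nirenberg
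inequality outside the disc of radius $Rt^{1/2}$. By \eqref{smooth} and Step 3,
\[
\|\nabla V(t)\|_{L^2(|x|\ge Rt^{1/2})}
\le Cq(R)^{2/3}\|\nabla^3V(t)\|_2^{1/3}+\frac{Cq(R)}{Rt^{1/2}}
\le Ct^{-1/2}R^{-7/6}.
\]
The integral of $|\nabla V(t)|$ over $Rt^{1/2}\le|x|\le2Rt^{1/2}$ is therefore at
most $CR^{-1/6}$. Its integral over $|x|\le t^{1/2}$ is bounded by \eqref{smooth}.
Summing over dyadic $R$, we find that
$\omega=\operatorname{curl}(\alpha\Theta+V)$ is bounded in $L^1$, uniformly in
$t>0$. The same tail estimate and the smoothness of $V$ give
$\omega\in C((0,\infty);L^1\cap L^\infty)$.

As $t\to0$, $\omega(t)$ tends to $\alpha\delta_0$ in distributions, and hence
weakly as a measure. The field $\alpha\Theta+V$ is solenoidal and lies in $L^4$,
so it is the Biot--Savart velocity of $\omega$. Lemma \ref{dirac} gives
$V\equiv0$.
\end{proof}

\begin{lemma}\label{limit}
Let $\lambda_n\to\infty$, and put
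\[
\vr_n(x,t)=\vr(\lambda_nx,\lambda_n^2t),\qquad
v_n(x,t)=\lambda_nv(\lambda_nx,\lambda_n^2t).
\]
Then $\vr_n(t)\rightharpoonup1$ weakly-$*$ in $L^\infty$, locally uniformly in
$t>0$, and $v_n\to0$ in $L^2_{\rm loc}(\R^2\times(0,\infty))$.
\end{lemma}

\begin{proof}
It suffices to argue along a subsequence. Define $u_n$ and $U_n$ in the same way
as $v_n$. Note that $U_n=\alpha\Theta$ outside a disc which shrinks to the origin.
By \eqref{unif}, for $t\ge\lambda_n^{-2}$,
\begin{equation}\label{resc}
\|\vr_n^{1/2}v_n(t)\|_2^2
+\int_t^{2t}\big(\|\nabla v_n\|_2^2+s^{-1}\|v_n\|_2^2\big)\,ds\le C .
\end{equation}
We may thus assume that $v_n\rightharpoonup V$ in
$L^2_{\rm loc}((0,\infty);H^1(\R^2))$.

\emph{The density.} For $\psi\in C_c^\infty(\R^2)$, the continuity equation gives
\[
\Big|\frac d{dt}\int\vr_n\psi\,dx\Big|\le C(\psi)(1+t^{-1/2}).
\]
Hence $\vr_n(t)\rightharpoonup\vr_\infty(t)$ weakly-$*$, locally uniformly in
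$t>0$. The convergence is then also locally uniform in $H^{-1}_{\rm loc}$, so
$\vr_nv_n\rightharpoonup\vr_\infty V$. Thus $\vr_\infty$ solves the continuity
equation with velocity $\alpha\Theta+V$. By \eqref{mean} and the last display, its
initial value is $1$.

Dyadic summation in \eqref{resc} shows that $V\in L^1(0,T;H^1)$ for every $T$. Also
$\|\Theta\|_\infty+\|\nabla\Theta\|_2\le Ct^{-1/2}$. Lemma \ref{transport} applies
and gives $\vr_\infty\equiv1$. In particular $\vr_nv_n\rightharpoonup V$, and so
$V\in L^\infty(0,\infty;L^2_\sigma)$.

\emph{Strong convergence.} Fix a compact interval $I\subset(0,\infty)$ and
$\varphi\in\cD$. For large $n$, $\varphi$ is an admissible test field in
$\lambda_n^{-1}\Omega$. Estimate \eqref{dt} is scale invariant. Together with
\eqref{unif}, it bounds $\int\vr_nv_n\cdot\varphi\,dx$ in $W^{1,1}(I)$, so this
sequence is precompact in $L^2(I)$. Moreover,
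\[
\Big\|\int(\vr_n-1)v_n\cdot\varphi\,dx\Big\|_{L^2(I)}
\le\sup_{t\in I}\|(\vr_n-1)\varphi\|_{H^{-1}}\,\|v_n\|_{L^2(I;H^1)}\to0 .
\]
Therefore $\int v_n\cdot\varphi\,dx\to\int V\cdot\varphi\,dx$ in $L^2(I)$. The set
$\cD$ is dense in $L^2_\sigma(\R^2)$, and $v_n$ is solenoidal and bounded in
$L^2(I;L^2)$. The convergence thus extends to every $\varphi\in L^2(\R^2)$. With
the bound in $L^2(I;H^1)$ and Rellich's theorem, we conclude that $v_n\to V$ in
$L^2(I;L^2_{\rm loc})$.

\emph{The limit equation.} We can now pass to the limit in the rescaled form of
\eqref{weak}, for $\varphi\in\cD$. Since $\Theta_t=\Delta\Theta$ and
$\Theta\cdot\nabla\Theta$ is a gradient, the result is the weak form of \eqref{V}.
By Lemma \ref{dense}, it holds for all solenoidal test fields.

Finally, $\lambda_n(\vr_0v_0)(\lambda_n\cdot)\rightharpoonup0$ in $L^2$. Hence
\eqref{int} and \eqref{unif} give
\[
\Big|\int V(t)\cdot\varphi\,dx\Big|
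\le C\big(t^{1/2}\|\nabla\varphi\|_2+t^{1/4}\|\varphi\|_4\big),\qquad\varphi\in\cD .
\]
It follows that $V(t)\rightharpoonup0$ as $t\to0$. Theorem \ref{rigid} shows that
$V\equiv0$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

\emph{Proof of (i).} Put $H(t)=\int\bar x^{-2}|v|^2dx$. For $\lambda_n^2=t$, a
change of variables and \eqref{resc} give
\[
\int_t^{2t}H\,ds\le\int_1^2\!\!\int_{B(0,R)}|v_n|^2\,dx\,ds+CR^{-2}.
\]
By Lemma \ref{limit}, $\int_t^{2t}H\,ds\to0$ as $t\to\infty$. On the other hand,
\eqref{EI} and \eqref{U1} imply
\[
\Big|\frac12E'+\|\nabla v\|_2^2\Big|
=\Big|\int(\Delta U-\vr\dot U)\cdot v\,dx\Big|\le C\big(H+t^{-1/2}H^{1/2}\big).
\]
Consequently, for each fixed $k\ge1$,
\begin{equation}\label{almost}
\sup_{e^{-k}t\le s\le t}\Big|E(t)+2\int_s^ta^2\,\frac{d\tau}\tau-E(s)\Big|\to0
\qquad\text{as }t\to\infty .
\end{equation}

Take any sequence $t_n\to\infty$. Since $E$ is bounded, \eqref{almost} provides
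times $s_n\in[e^{-k}t_n,t_n]$ with $a(s_n)^2\le C/k$ for large $n$. Here $C$ does
not depend on $k$. By \eqref{b}, $v(s_n)$ is bounded in $L^2$, and
$\|\nabla v(s_n)\|_2\to0$. Thus $v(s_n)\rightharpoonup0$ in $L^2$, and the first
term on the right of \eqref{key} tends to zero. From \eqref{almost}, \eqref{key}
and \eqref{unif} we obtain
\[
\limsup_{n\to\infty}E(t_n)\le\limsup_{n\to\infty}E(s_n)\le Ck^{-1/4}.
\]
As $k$ is arbitrary, $E(t)\to0$. Then \eqref{almost} gives
\begin{equation}\label{diss}
\int_t^{2t}\|\nabla v\|_2^2\,ds\to0,
\end{equation}
and \eqref{conv1} follows.

\medskip
\emph{Proof of (ii).} Existence is Theorem \ref{exist}. Let $\Omega=\R^2$, so that
$y_*=t\|\nabla U(t)\|_2^2$ is constant. For $0<\eta<1/2$, \eqref{diss} implies
\[
Y_\eta(t):=\int_{(1-\eta)t}^t\|\nabla u\|_2^2\,ds\longrightarrow y_*|\log(1-\eta)| .
\]
Averaging \eqref{H1} over $s\in((1-\eta)t,t)$ gives
$t\|\nabla u(t)\|_2^2\le\eta^{-1}Y_\eta e^{CY_\eta}$. Letting $t\to\infty$ and then
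$\eta\to0$, we get
\begin{equation}\label{limsup}
\limsup_{t\to\infty}t\|\nabla u(t)\|_2^2\le y_* .
\end{equation}

By \eqref{limsup} and \eqref{b}, the fields $z_t(x)=t^{1/2}v(t^{1/2}x,t)$ are
bounded in $H^1$ for large $t$. Let $z$ be a weak limit along a sequence
$t\to\infty$. The convergence is strong in $L^2_{\rm loc}$, and
$\vr(t^{1/2}\cdot,t)\rightharpoonup1$ by Lemma \ref{limit}. Hence
$\|z\|_2^2\le\liminf E(t)=0$. So $z_t\rightharpoonup0$ in $H^1$, and
\eqref{limsup} shows that
\[
a(t)^2=t\|\nabla u(t)\|_2^2-y_*-2\alpha\int\nabla\Theta(1):\nabla z_t\,dx
\longrightarrow0 .
\]
Then $b(t)\to0$ by \eqref{b}, which proves \eqref{conv2}.

\medskip
\emph{Proof of (iii).} Now $\|v(t)\|_2\to0$ by (i), and
\[
v_t+\cA v=-\mathbb P\big(v\cdot\nabla v+U\cdot\nabla v+v\cdot\nabla U
+U_t+U\cdot\nabla U-\Delta U\big).
\]
By \eqref{agmon}, \eqref{U1} and the bound on $\|v\|_2$, the $L^2$ norm of the
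right side is at most
\[
C\big(\|\cA v\|_2^{1/2}\|\nabla v\|_2+t^{-1/2}\|\nabla v\|_2+t^{-1}\big).
\]
Testing with $\cA v$ and using Young's inequality, we find
\[
\frac d{dt}\|\nabla v\|_2^2\le C\big(\|\nabla v\|_2^4+t^{-2}\big).
\]
Apply Gronwall's inequality on $[s,t]$, using \eqref{unif}, and average over
$s\in((1-\eta)t,t)$ with $0<\eta<1/2$. This gives
\[
t\|\nabla v(t)\|_2^2\le\frac C\eta\int_{t/2}^t\|\nabla v\|_2^2\,ds+C\eta .
\]
By \eqref{diss}, letting $t\to\infty$ and then $\eta\to0$ proves \eqref{conv2}.
The proof of Theorem \ref{main} is complete. \qed

\end{document}
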